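\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ass}{Assumption}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\bs}{\bar\sigma}
\newcommand{\hW}{\widehat W}

\begin{document}

\title{Quasi-linear Super-parabolic Backward SPDEs and the Four Step Scheme with Random Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
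\maketitle

\begin{abstract}
We prove that systems of super-parabolic backward stochastic partial differential equations, with leading coefficients depending on the solution, are uniquely solvable on every time interval. The data are random and merely measurable in $(\omega,t)$, the dimensions are arbitrary, and no smallness or monotonicity is assumed. As a consequence, the theorem of Ma, Protter and Yong and of Delarue on coupled forward-backward SDEs extends to random coefficients. Quadratic growth of triangular type in the gradient is allowed. Super-parabolicity cannot be replaced by ordinary non-degeneracy.
\end{abstract}

\section{Introduction}

Backward stochastic differential equations (BSDEs) originate in the work of Bismut \cite{Bi} and of Pardoux and Peng \cite{PP}. In control, games and finance they usually come coupled with a forward equation. The coupled system (FBSDE) is a two-point boundary value problem, and Lipschitz coefficients guarantee its solvability only over a short time \cite{An}. The basic global theorem says that noise removes this restriction. If the coefficients are deterministic and the forward diffusion is non-degenerate, the FBSDE is uniquely solvable on every interval. This was proved by Ma, Protter and Yong \cite{MPY} with their four step scheme, and by Delarue \cite{De02} for Lipschitz data. Both proofs rest on the gradient estimate for quasi-linear parabolic systems in \cite[Chapter VII]{LSU}. For random coefficients the parabolic system becomes a system of backward stochastic partial differential equations (BSPDEs). Extending the scheme to that case has been one of the aims of the theory of BSPDEs since Ma and Yong \cite{MY97,MY}.

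We study the FBSDE
\begin{equation}\label{fbsde}
\left\{\begin{aligned}
dX_s&=b(s,X_s,Y_s,Z_s)\,ds+\sigma(s,X_s,Y_s)\,dW_s+\bs(s,X_s,Y_s)\,dB_s,\\
dY_s&=-f(s,X_s,Y_s,Z_s)\,ds+Z'_s\,dW_s+\bar Z_s\,dB_s,\\
X_t&=\xi,\qquad Y_T=g(X_T),
\end{aligned}\right.
\end{equation}
where $X\in\bR^d$, $Y\in\bR^N$, $Z=(Z',\bar Z)$, and $W,B$ are independent Brownian motions. The data $b,\sigma,\bs,f,g$ may depend on the past of $W$ in an arbitrary measurable way, and do not depend on $B$. Thus $W$ drives both the state and a random environment, while $B$ drives the state only. This is the setting of Peng \cite{Pe}. The relation $Y_s=u(s,X_s)$ leads to the system
\begin{equation}\label{bspde}
\left\{\begin{aligned}
-du&=\big[a^{ij}(t,x,u)\partial_i\partial_ju+\sigma^{i\mu}(t,x,u)\partial_iv^\mu
+Du\,b(t,x,u,z)+f(t,x,u,z)\big]dt-v\,dW_t,\\
u(T)&=g,
\end{aligned}\right.
\end{equation}
with $a=\frac12(\sigma\sigma^*+\bs\bs^*)$ and $z=(v+Du\,\sigma,\,Du\,\bs)$. It is super-parabolic when $\bs\bs^*$ is uniformly positive definite.

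We show that under this condition \eqref{fbsde} and \eqref{bspde} are uniquely solvable for every $T$, whenever the data are Lipschitz in $(x,y,z)$ and bounded at $(y,z)=0$ (Theorems \ref{thm:pde} and \ref{thm:fbsde}). For deterministic data and $\sigma=0$ this is the Lipschitz case of Delarue's theorem. We also allow $f$ to grow quadratically in $\bar Z$, with the triangular structure of Bensoussan and Frehse \cite{BF}. The Markovian theory of such systems is due to \cite{BF}, Xing and \v Zitkovi\'c \cite{XZ}, and Jackson \cite{Ja}. As in \cite{De02}, the diffusion coefficients do not depend on $Z$.

The global results on FBSDEs with random coefficients known to us need additional structure: monotonicity \cite{HP,PW}, weak coupling \cite{PT}, or conditions on the derivatives of the coefficients when $Y$ is scalar \cite{Zh,MWZZ}. Ma, Yin and Zhang \cite{MYZ} related well-posedness to Sobolev solutions of the BSPDE. Fromm and Imkeller \cite{FI} showed that $u$ can be continued as long as its Lipschitz constant stays bounded. What has been missing is a bound for this constant.

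For linear and semi-linear BSPDEs there are the $L^p$ theory of Du, Qiu and Tang \cite{DQT}, which is our starting point, and the recent Schauder theory of Li, Tang and Ye \cite{LTY}. Nonlinear scalar equations with given leading coefficients are treated in \cite{QT,DC}, and viscosity solutions of scalar Bellman equations in \cite{Qi}. These works do not cover systems whose leading coefficients depend on the solution.

Our proof has the outline of Delarue's probabilistic argument \cite{De03} and of its quadratic version \cite{Ja}. A H\"older estimate makes a BMO norm small on short intervals, and this smallness bounds the gradient (compare Delbaen and Tang \cite{DT}). Two things change in the random case.

First, even for data independent of $x$, the solution $u$ can be any bounded martingale of $W$. So $u$ has no uniform modulus of continuity in time, and $Z$ need not be small in BMO on short intervals. We prove regularity in $x$ only and smallness of $\bar Z$ only, and show that this suffices.

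Second, \cite{De03,Ja} obtain the H\"older estimate from the Krylov--Safonov theory for deterministic coefficients. We use instead that the gradient of the leading coefficients is dominated by $1+|z|$. Its energy is therefore bounded at every scale, both along the diffusion and for Lebesgue measure. The first bound lets us apply Nash's entropy method \cite{Na} to the conditional law of $X$ given $W$. The second lets us apply Moser's logarithmic estimate \cite{Mo} to the BSPDE.

Section 2 fixes the notation and collects known results. Section 3 contains two It\^o formulas for Sobolev solutions, and Section 4 the oscillation estimate. The main theorems are stated and proved in Section 5. Section 6 gives an application to games and shows that super-parabolicity is needed.

\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm of vectors and matrices and $^*$ for transposition. Repeated indices $i,j,\mu$ are summed. The Brownian motions $W$ and $B$ have dimensions $m$ and $\bar m$, and $\hW=(W,B)$. Let $(\sF_t)$ be the augmented filtration of $W$. Let $(\sG_t)$ be the augmented filtration generated by $\hW$ and by an independent uniform variable known at time $0$. Put $E_t=E[\,\cdot\,|\sG_t]$.

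A \emph{field} is a jointly measurable function which is $(\sF_t)$-predictable in $(\omega,t)$ and Borel in the other variables. In particular, fields do not depend on $B$. Let $\varpi(x)=(1+|x|^2)^{-d/2}$. For a compact interval $I\subset[0,T]$, let $\bH^n(I)$ be the space of fields $h$ with $\varpi h\in L^2(\Omega\times I;H^n(\bR^d))$, and
\[
\cS(I)=\big\{(U,V)\in\bH^2(I)\times\bH^1(I):\ \varpi U\in L^2(\Omega;C(I;H^1(\bR^d)))\big\}.
\]

Fix $\lambda>0$. A field $\Sigma(t,x)=(\sigma,\bs)(t,x)\in\bR^{d\times(m+\bar m)}$ is \emph{admissible} if it is bounded, uniformly Lipschitz in $x$, and $\bs\bs^*\ge\lambda \mathrm{Id}$. For such a field put $a=\frac12\Sigma\Sigma^*$, $\cL=a^{ij}\partial_i\partial_j$ and $\cM V=\sigma^{i\mu}\partial_iV^\mu$, where $V^\mu$ is the $\mu$-th column of $V$. Consider, for vector-valued $U$, the equation
\begin{equation}\label{lin}
-dU=(\cL U+\cM V+F)\,dt-V\,dW_t,
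\end{equation}
understood in integrated form in $L^2(\varpi^2dx)$. We set
\[
\bar z_U=DU\,\bs,\qquad z_U=(V+DU\,\sigma,\ \bar z_U).
\]
Then, with $C$ depending only on $\lambda$ and $\sup|\Sigma|$,
\begin{equation}\label{coer}
|DU|\le C|\bar z_U|,\qquad |V|\le C|z_U|.
\end{equation}

\begin{lem}\label{lem:lin}
Let $\Sigma$ be admissible, $I=[t_0,t_1]$, and $\varpi G\in L^2(\Omega,\sF_{t_1};H^1)$.

(i) Let $F(t,x,z)$ be a field, uniformly Lipschitz in $z$, with $F(\cdot,\cdot,0)\in\bH^0(I)$. Then \eqref{lin} with $F=F(t,x,z_U)$ and $U(t_1)=G$ has a unique solution in $\cS(I)$. If $F$ does not depend on $z$, the norm of the solution is at most a constant times the sum of the norms of $F$ and $G$. The constant depends on $\Sigma$ only through $\lambda$, its bound and its Lipschitz constant.

(ii) If $(U,V)\in\cS(I)$ solves \eqref{lin} with $F\in\bH^1(I)$, then $(DU,DV)\in\cS([t_0,t'])$ for every $t'<t_1$.

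(iii) If $U$ is scalar, $F=\bar z_U\theta$ with a bounded field $\theta$, and $0\le G\le1$, then $0\le U\le 1$.
\end{lem}

\begin{proof}
Multiplication by $\varpi$ only adds lower order terms with bounded Lipschitz coefficients. For $F$ independent of $z$, assertion (i) is \cite[Theorem 5.5]{DQT} with $p=2$ and $n=0$, applied to each component. Continuity in $H^1$ comes from It\^o's formula for the square of the norm \cite{Ro}. If $G=0$, It\^o's formula for $e^{\kappa t}\|\varpi U\|_2^2$ and an integration by parts give, for large $\kappa$,
\[
E\int_Ie^{\kappa t}\|\varpi z_U\|_2^2\,dt\le \frac C\kappa\,E\int_Ie^{\kappa t}\|\varpi F\|_2^2\,dt .
\]
So the general case follows by contraction. For (ii), apply the same theorem with $n=1$ to $(t_1-t)U$. Assertion (iii) is the comparison theorem \cite[Theorem 6.3]{DQT}, applied to $U$ and $1-U$.
\end{proof}

For a $(\sG_t)$-predictable process $H$ and $I=[t_0,t_1]$, define the BMO norm
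\[
\|H\|_I^2=\sup_{s\in I}\ \operatorname*{ess\,sup}\ E_s\int_s^{t_1}|H_\tau|^2d\tau .
\]
All $(\sG_t)$-martingales are continuous, so stopping times give the same supremum. The following facts are standard; see \cite{Ka}.

\begin{lem}\label{lem:bmo}
We have $E_s\big(\int_s^{t_1}|H|^2d\tau\big)^2\le2\|H\|_I^4$. Let $\theta$ be an $\bR^{\bar m}$-valued process, vanishing outside $I$, with $\|\theta\|_I\le A$. Then the stochastic exponential of $\int\theta\cdot dB$ defines a probability $\bP^\theta$ equivalent to $\bP$, under which $\hW^\theta=(W,B-\int\theta\,ds)$ is a $(\sG_t)$-Brownian motion. The BMO norms under $\bP$ and $\bP^\theta$ are equivalent, with constants depending only on $A$.
\end{lem}

This change of measure leaves $W$ unchanged. Hence
\begin{equation}\label{env}
E^\theta_s\eta=E[\eta|\sF_s]\qquad\text{for bounded $\sF_T$-measurable }\eta .
\end{equation}

A solution of \eqref{fbsde} is always a $(\sG_t)$-adapted triple with $E[\sup|X|^2+\sup|Y|^2+\int|Z|^2ds]<\infty$. We recall the short time theory \cite{An,De02,FI,MY}.

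\begin{lem}\label{lem:short}
Let the fields $b,f$ and $\Sigma=\Sigma(t,x,y)$ be $K'$-Lipschitz in $(x,y,z)$ and bounded by $K'$ at $(y,z)=0$. For every $L$ there is $\delta=\delta(K',L)>0$ with the following properties. Let $t_1-t_0\le\delta$, and let the $\sF_{t_1}$-measurable terminal function $g$ be bounded by $L$ and $L$-Lipschitz.

(i) For $t\in[t_0,t_1]$ and $\xi\in L^2(\sG_t)$, the FBSDE on $[t,t_1]$ has a unique solution, which is the limit of the Picard iterates. Uniqueness persists in any larger filtration in which $\hW$ is a Brownian motion.

(ii) There is a field $u$ on $[t_0,t_1]$, bounded by $L+1$ and $(L+1)$-Lipschitz in $x$, such that all these solutions satisfy $Y_s=u(s,X_s)$ a.s.\ for every $s$.

(iii) The solution is continuous in $\xi\in L^2$. It is also continuous in $(b,g)$ under pointwise convergence in probability with fixed $K'$ and $L$.
\end{lem}

In (ii), $u(t,x)$ is the value of $Y_t$ for $\xi=x$. It is $\sF_t$-measurable because that solution can be built from $W$ and the increments of $B$ after $t$. The bounds $L+1$ hold because the constants in the usual estimates tend to those of $g$ as $\delta\to0$.

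A bounded field $u$ on $[t_0,T]$, uniformly Lipschitz in $x$ and with $u(T)=g$, is a \emph{decoupling field} if the following holds. On all sufficiently short intervals $[t,t']$, and for all $\xi$, the solution with terminal function $u(t',\cdot)$ satisfies $Y_t=u(t,\xi)$.

For coefficients as in Lemma \ref{lem:short}, there is at most one decoupling field. If it exists, then \eqref{fbsde} has a unique solution on $[t,T]$ for $t\ge t_0$, and $Y_s=u(s,X_s)$ \cite{De02,MWZZ}. Indeed, existence follows by solving on consecutive short intervals. By backward induction every solution satisfies $Y=u(\cdot,X)$ at the endpoints of these intervals, and this gives uniqueness.

\section{It\^o formulas for Sobolev solutions}

Let $\Sigma$ be admissible. We call $\xi$ \emph{regular} if it is $\sG_0$-measurable and has a density in $C_c^\infty(\bR^d)$. The \emph{diffusion started from} $(t,\xi)$, with $\xi$ regular, is the solution of
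\[
X_s=\xi+\int_t^s\Sigma(\tau,X_\tau)\,d\hW_\tau .
\]

\begin{lem}\label{lem:dens}
The law of $X_s$ given $\sF_T$ has a density $\rho_s$. It belongs to $L^2(\Omega;C([t,T];L^2))\cap L^2(\Omega\times[t,T];H^1)$ and solves
\begin{equation}\label{fp}
d\rho=\partial_i\big(a^{ij}\partial_j\rho+\rho\,\partial_ja^{ij}\big)ds-\partial_i(\sigma^{i\mu}\rho)\,dW^\mu_s .
\end{equation}
There is a constant $C$, depending on $\Sigma$ and $\xi$, such that for all $s$ and all $\sF_T\otimes\mathcal B(\bR^d)$-measurable $h$,
\begin{equation}\label{occ}
\|h(X_s)\|_{L^{3/2}(\Omega)}\le C\|\varpi h\|_{L^2(\Omega\times\bR^d)} .
\end{equation}
\end{lem}

\begin{proof}
If $\Sigma$ has bounded $x$-derivatives of all orders, the first two assertions are classical \cite{Ro}. One transports the initial density by the stochastic flow and averages over $B$. In this case It\^o's formula shows that the drift of $\int\varpi^{-6}\rho^4dx$ is at most
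\[
\int\varpi^{-6}\big(-6\rho^2|D\rho\,\bs|^2+C\rho^3|D\rho|+C\rho^4\big)dx\le C\int\varpi^{-6}\rho^4dx .
\]
So $E\int\varpi^{-6}\rho_s^4\,dx\le C$, with a constant depending on $\Sigma$ only through $\lambda$, its bound and its Lipschitz constant.

In general, mollify $\Sigma$ in $x$. The mollified fields are admissible, with $\lambda/2$ in place of $\lambda$. They converge uniformly, and their gradients converge boundedly almost everywhere. Hence the diffusions converge in $L^2$. By the energy estimate, their densities converge to the variational solution of \eqref{fp}. This proves the first two assertions, and the $L^4$ bound persists by Fatou's lemma. H\"older's inequality applied to $E\int|\varpi h|^{3/2}\,\varpi^{-3/2}\rho_s\,dx$ gives \eqref{occ}.
\end{proof}

\begin{lem}\label{lem:iw}
Let $(U,V)\in\cS([t,t_1])$ solve \eqref{lin} with $F\in\bH^0([t,t_1])$. Then $U(s,X_s)$ has a continuous modification $Y$, and
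\[
dY_s=-F(s,X_s)\,ds+Z_s\,d\hW_s,\qquad Z_s=z_U(s,X_s).
\]
Both $\sup|Y|$ and $(\int|Z|^2ds)^{1/2}$ belong to $L^{3/2}(\Omega)$.
\end{lem}

\begin{proof}
Denote mollification in $x$ by a superscript $\eps$. The It\^o--Wentzell formula \cite{Kr11} gives
\[
dU^\eps(s,X_s)=\big[\cL U^\eps+\cM V^\eps-(\cL U+\cM V+F)^\eps\big](s,X_s)\,ds+z_{U^\eps}(s,X_s)\,d\hW_s .
\]
The last term is a martingale, since $|z_{U^\eps}|\le C_\eps\varpi^{-1}(\|\varpi U\|_2+\|\varpi V\|_2)$ and $X$ has all moments.

The bracket tends to $-F$ in $\bH^0$. By \eqref{occ}, the drift converges in $L^{3/2}(\Omega\times[t,t_1])$, and $U^\eps(s,X_s)\to U(s,X_s)$ in $L^{3/2}(\Omega)$ for each $s$. So the martingales converge in $L^{3/2}$ at time $t_1$. By the inequalities of Doob and Burkholder--Davis--Gundy, their integrands converge in $L^{3/2}(\Omega;L^2(t,t_1))$. The limit is $Z$, again by \eqref{occ}.
\end{proof}

For $0<r\le1$ and a centre $x_0\in\bR^d$, put
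\[
\gamma_r(x)=(2r)^{-d}\exp\Big(-\frac1r\sum_i|x^i-x_0^i|\Big).
\]
This is a probability density with $|D\gamma_r|\le\sqrt d\,\gamma_r/r$. It satisfies the Poincar\'e inequality with constant $4r^2$. For a matrix $z$, the expression $D^2\Phi(z,z)$ is summed over the columns of $z$.

\begin{lem}\label{lem:avg}
Let $(U,V)\in\cS(I)$ solve \eqref{lin} with $F\in\bH^0(I)$. If $U$ is bounded and $\Phi$ is smooth, then
\[
d\!\int\!\Phi(U)\gamma_rdx=\Big(\int\!\big[\tfrac12D^2\Phi(U)(z_U,z_U)-D\Phi(U)F\big]\gamma_rdx+\mathcal R\Big)ds
+\Big(\int\! D\Phi(U)V\gamma_rdx\Big)dW_s,
\]
where
\begin{equation}\label{rem}
|\mathcal R|\le C_0\int\big(r^{-1}+|D\Sigma|\big)\,|D\Phi(U)z_U|\,\gamma_r\,dx .
\end{equation}
The constant $C_0$ depends only on $\lambda$, $\sup|\Sigma|$ and the dimensions.
\end{lem}

\begin{proof}
Put $w=\Phi(U)$ and $q=D\Phi(U)V$. For almost every $x$, It\^o's formula and the chain rule give
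\[
-dw=\big[\cL w+\cM q+D\Phi(U)F-\tfrac12D^2\Phi(U)(z_U,z_U)\big]ds-q\,dW_s .
\]
Integrate against $\gamma_r$, using the stochastic Fubini theorem. Then
\[
\mathcal R=-\int(\cL w+\cM q)\gamma_r\,dx=\int\big[\partial_jw\,\partial_i(a^{ij}\gamma_r)+q^\mu\partial_i(\sigma^{i\mu}\gamma_r)\big]dx .
\]
Since $z_w=D\Phi(U)z_U$, the bound \eqref{rem} follows from \eqref{coer}.
\end{proof}

\section{An oscillation estimate}

The constant in the next proposition depends neither on the Lipschitz constant of $\Sigma$, nor on the bound of $\theta$, nor on the initial densities.

\begin{prop}\label{prop:osc}
Let $\Sigma$ be admissible with $|\Sigma|\le\Lambda$. Let $\theta$ be a bounded $\bR^{\bar m}$-valued field, and put $H=|D\Sigma|+|\theta|$. Let $0<r\le1$ and $I=[t,t+r^2]$. Let $X,X'$ be the diffusions started from $(t,\xi)$ and $(t,\xi')$, where $|\xi-x_0|\le r$ and $|\xi'-x_0|\le r$. Assume that
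\begin{equation}\label{hyp}
E\Big[\int_I\Big(H^2(s,X_s)+H^2(s,X_s')+\int H^2(s,x)\gamma_r\,dx\Big)ds\,\Big|\,\sF_t\Big]\le A .
\end{equation}
If $(w,q)\in\cS(I)$ solves \eqref{lin} with $F=\bar z_w\theta$, and $0\le w\le1$, then
\[
E\big[w(t,\xi)-w(t,\xi')\,\big|\,\sF_t\big]\le1-c_0 .
\]
Here $c_0\in(0,1)$ depends only on $\lambda,\Lambda,A$ and the dimensions.
\end{prop}

\begin{proof}
We may condition $\bP$ on an arbitrary event of $\sF_t$ of positive probability. So it suffices to prove the inequality for the plain expectation.

Brownian scaling multiplies $H$ by $r$ and preserves \eqref{hyp}. We may thus take $t=0$, $r=1$, $x_0=0$, without assuming $\sF_0$ trivial. Write $\gamma=\gamma_1$.

The assertion is unchanged if we replace $w$ by $1-w$ and exchange $\xi$ and $\xi'$. So we may assume that
\begin{equation}\label{half}
\bP\Big(\int w(1,x)\gamma\,dx\ge\tfrac12\Big)\ge\tfrac12 .
\end{equation}
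As $w\le1$, it remains to prove $Ew(0,\xi')\ge c_0$. We drop the primes.

\emph{Step 1. The conditional law does not concentrate.} Let $\rho$ be as in Lemma \ref{lem:dens}, and put
\[
\varphi(y)=(1+y)\log(1+y)-y,\qquad S(s)=E\int\varphi(\rho_s)\,dx,\qquad \mathcal I_s=\int\frac{|D\rho_s|^2}{1+\rho_s}\,dx .
\]
We have $\varphi(0)=\varphi'(0)=0$, and $\varphi''(y)=1/(1+y)$ is bounded for $y\ge0$. So It\^o's formula \cite{Kr13} applies to $\int\varphi(\rho_s)dx$. By \eqref{fp} its drift is
\begin{align*}
&\int\varphi''(\rho)\Big[-\partial_i\rho\,\big(a^{ij}\partial_j\rho+\rho\,\partial_ja^{ij}\big)
+\tfrac12\sum_\mu\big(\sigma^{i\mu}\partial_i\rho+\rho\,\partial_i\sigma^{i\mu}\big)^2\Big]dx\\
&\qquad\le\int\varphi''(\rho)\Big[-\tfrac\lambda2|D\rho|^2+CH\rho|D\rho|+CH^2\rho^2\Big]dx
\le-\tfrac\lambda4\,\mathcal I_s+C\int H^2\rho\,dx .
\end{align*}

The function $\psi=\sqrt{1+\rho}-1$ satisfies $\|\psi\|_2^2\le\int\rho\,dx=1$ and $\|D\psi\|_2^2=\mathcal I_s/4$. Moreover $\varphi(\rho)\le C(\psi^2+\psi^{2+2/d})$. The Gagliardo--Nirenberg inequality $\int\psi^{2+2/d}dx\le C\|D\psi\|_2\|\psi\|_2^{1+2/d}$ therefore gives $E\mathcal I_s\ge cS(s)^2-1$. Hence
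\[
S'\le-cS^2+h,\qquad h(s)=C\big(1+EH^2(s,X_s)\big),\qquad\int_0^1h\,ds\le C .
\]
The function $\tilde S(s)=S(s)-\int_0^sh\,d\tau$ is non-increasing, and $\tilde S'\le-c\tilde S^2$ where it is positive. So $\tilde S(s)\le1/(cs)$, whatever the value of $S(0)$. Thus $S\le C$ on $[\frac12,1]$. For $R\ge10$ and $s\in[\frac12,1]$ we obtain
\begin{equation}\label{ui}
E\int_{\{\rho_s>R\}}\rho_s\,dx\le\frac C{\log R},\qquad \bP(|X_s|>R)\le\frac C{R^2}.
\end{equation}

\emph{Step 2. The logarithm of $w$ has small energy.} For $\kappa\ge1$ let
\[
\Psi(y)=-\kappa^{-1}\log(y+e^{-\kappa}),\qquad 0\le y\le 1 .
\]
Then $|\Psi|\le1$ and $\Psi''=\kappa(\Psi')^2$. By convexity, $\Psi(y)\le1-y$. Put
\[
\ell=\Psi(w),\qquad\zeta=\Psi'(w)z_w,\qquad\bar\ell_s=\int\ell(s,x)\gamma\,dx .
\]
By Lemma \ref{lem:iw}, the process $\ell(s,X_s)$ has martingale integrand $\zeta(s,X_s)$. Its drift is at least
\[
\Big(\frac\kappa2|\zeta|^2-H|\zeta|\Big)(s,X_s)\ge\Big(\frac\kappa4|\zeta|^2-\frac{H^2}\kappa\Big)(s,X_s).
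\]
By Lemma \ref{lem:avg} and \eqref{coer}, the martingale integrand of $\bar\ell$ is bounded by $C\int|\zeta|\gamma\,dx$. Its drift is at least
\[
\int\Big(\frac\kappa2|\zeta|^2-C(1+H)|\zeta|\Big)\gamma\,dx\ge\int\Big(\frac\kappa4|\zeta|^2-\frac{C(1+H^2)}\kappa\Big)\gamma\,dx .
\]
Both processes are bounded by $1$. We localize, take expectations and use \eqref{hyp} to get
\[
E\int_0^1\Big(|\zeta(s,X_s)|^2+\int|\zeta(s,x)|^2\gamma\,dx\Big)ds\le\frac C\kappa .
\]
So the martingale parts of both processes are $O(\kappa^{-1/2})$ in $L^2$. The negative parts of their drifts are $O(\kappa^{-1})$ in $L^1$. Consequently, for $s\in[0,1]$,
\begin{equation}\label{mono}
E\big(\ell(0,\xi)-\ell(s,X_s)\big)^++E\big(\bar\ell_s-\bar\ell_1\big)^+\le C\kappa^{-1/2}.
\end{equation}
Since $|D\ell|\le C|\zeta|$, the Poincar\'e inequality gives
\begin{equation}\label{poin}
E\int_0^1\!\!\int|\ell(s,x)-\bar\ell_s|\,\gamma\,dx\,ds\le C\kappa^{-1/2}.
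\end{equation}

\emph{Step 3. Conclusion.} On the set $\{|x|\le R,\ \rho_s\le R\}$ we have $\rho_s\le C(R)\gamma$. So \eqref{ui} and \eqref{poin} yield
\[
E\int_{1/2}^1|\ell(s,X_s)-\bar\ell_s|\,ds=E\int_{1/2}^1\!\int|\ell-\bar\ell_s|\,\rho_s\,dx\,ds\le\frac C{\log R}+C(R)\kappa^{-1/2}.
\]
Combine this with \eqref{mono}, averaged over $s\in[\frac12,1]$. Choosing first $R$ and then $\kappa$ large, we get $E(\ell(0,\xi)-\bar\ell_1)^+\le\frac1{16}$. Thus $\ell(0,\xi)\le\bar\ell_1+\frac14$ with probability at least $\frac34$.

On the event in \eqref{half} we have $\bar\ell_1\le\frac12$. Hence $\ell(0,\xi)\le\frac34$ with probability at least $\frac14$, and
\[
Ew(0,\xi)\ge\tfrac14\big(e^{-3\kappa/4}-e^{-\kappa}\big)=:c_0.\qedhere
\]
\end{proof}

\section{Global solution of quasi-linear BSPDEs and FBSDEs}

\subsection{Assumptions and main theorems}

From now on $b(t,x,y,z)$, $f(t,x,y,z)$ and $\Sigma(t,x,y)=(\sigma,\bs)(t,x,y)$ are fields, and $g$ is $\sF_T\otimes\mathcal B(\bR^d)$-measurable. We write $z=(z',\bar z)\in\bR^{N\times m}\times\bR^{N\times\bar m}$. The $k$-th rows of $z$ and $\bar z$ are $z^k$ and $\bar z^k$. The following conditions hold for all $(\omega,t)$, with constants $\lambda,K>0$.

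\begin{ass}[super-parabolicity]\label{a1}
$\bs\bs^*(t,x,y)\ge\lambda\mathrm{Id}$.
\end{ass}

\begin{ass}\label{a2}
The functions $\Sigma$ and $g$ are $K$-Lipschitz in $(x,y)$, and $|\Sigma(t,x,0)|+|b(t,x,0,0)|+|g(x)|\le K$. The functions $b$ and $f$ are locally Lipschitz in $(x,y,z)$, and almost everywhere
\[
|b_z|\le K,\qquad|b_x|+|b_y|+|f_z|\le K(1+|\bar z|),\qquad|f_x|+|f_y|\le K(1+|\bar z|)^2 .
\]
\end{ass}

\begin{ass}\label{a3}
$|f^k|\le K\big(1+|y|+|z|+\sum_{l\le k}|\bar z^l|^2\big)$ for $k=1,\dots,N$.
\end{ass}

\begin{ass}\label{a4}
One of the following holds.

(a) $|f|\le K(1+|y|+|z|)$.

(b) There is a finite set $\mathcal V\subset\bR^N$ such that $\max_{\nu\in\mathcal V}\nu\cdot y>0$ for all $y\ne0$, and
\[
\nu\cdot f\le K(1+|y|)+K(1+|\bar z|)\,|\nu^*\bar z|,\qquad\nu\in\mathcal V .
\]
\end{ass}

\begin{rmk}
If $b,\Sigma,f,g$ are uniformly Lipschitz in $(x,y,z)$ and bounded at $(y,z)=0$, then Assumptions \ref{a2}--\ref{a4} hold. Assumptions \ref{a3} and \ref{a4}(b) are versions of the conditions called (BF) and (wAB) in \cite{XZ}.
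\end{rmk}

\begin{defn}
A \emph{solution} of \eqref{bspde} on $[t_0,T]$ is a pair $(u,v)\in\cS([t_0,T])$, with $u$ and $Du$ essentially bounded, which satisfies the equation and the terminal condition.
\end{defn}

In the rest of this section, $C$ depends only on $\lambda,K,T,\mathcal V$ and the dimensions, unless we say otherwise.

\begin{thm}\label{thm:pde}
Under Assumptions \ref{a1}--\ref{a4}, the system \eqref{bspde} has a unique solution on $[0,T]$, and $|u|+|Du|\le C$.
\end{thm}

\begin{thm}\label{thm:fbsde}
Under Assumptions \ref{a1}--\ref{a4}, for every $t\in[0,T]$ and $\xi\in L^2(\sG_t)$, the FBSDE \eqref{fbsde} has a unique solution with bounded $\bar Z$. It satisfies $Y_s=u(s,X_s)$ and $|Y|+|\bar Z|\le C$. If $b$ and $f$ are uniformly Lipschitz, it is the only square-integrable solution.
\end{thm}

\subsection{Energy estimates and the decoupling field}

Let $(u,v)$ be a solution on $[t_0,T]$. The field $\Sigma_u(t,x)=\Sigma(t,x,u(t,x))$ is admissible. The symbols $\cL$, $\cM$, $z=z_u$, $\bar z=\bar z_u$ and the word diffusion now refer to it.

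The right inverse $\bs^+=\bs^*(\bs\bs^*)^{-1}$ is bounded and Lipschitz in $(x,y)$, by Assumptions \ref{a1} and \ref{a2}. Put $\theta=\bs^+b(t,x,u,z)$. Then $(u,v)$ solves \eqref{lin} with $F=\bar z\theta+f\in\bH^0$. Along any diffusion $X$, the processes $Y=u(\cdot,X)$ and $Z=z(\cdot,X)$ satisfy, by Lemma \ref{lem:iw},
\begin{equation}\label{Y}
dY=-(\bar Z\theta+f)\,ds+Z\,d\hW .
\end{equation}
Here and below, fields are evaluated at $(s,X_s)$ when they appear as processes.

\begin{lem}\label{lem:energy}
We have $|u|\le C$. For every diffusion started at a time $t\ge t_0$, every $x_0$, and every $r\le1$ with $t+r^2\le T$,
\begin{equation}\label{energy}
\|Z\|_{[t,T]}\le C,\qquad E\Big[\int_t^{t+r^2}\!\!\int|z|^2\gamma_r\,dx\,ds\,\Big|\,\sF_t\Big]\le C .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1.} We first prove \eqref{energy} with constants that may depend on $R=\operatorname{ess\,sup}|u|$. The test function is of the kind used in \cite{LSU,BF,XZ}. Since $|D\Sigma_u|\le C(1+|Du|)$, there is $K_1$ with
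\[
|f^k|\le K_1\Big(1+|z|+\sum_{l\le k}|z^l|^2\Big),\qquad|\theta|+C_0|D\Sigma_u|\le K_1(1+|z|).
\]
Let $\Phi_0(y)=\sum_kA_ke^{4K_1y^k}$. Choose $A_N,\dots,A_1>0$ in this order so that
\[
4K_1^2\Big(A_le^{-4K_1R}-\sum_{k>l}A_ke^{4K_1R}\Big)\ge3,\qquad l=1,\dots,N .
\]
Comparing the coefficients of $|z^l|^2$, we get
\[
\tfrac12D^2\Phi_0(u)(z,z)-D\Phi_0(u)f\ge3|z|^2-C(1+|z|)\ge2|z|^2-C .
\]
Now put $\Phi=K_1^{-2}\exp(K_1^2\Phi_0)$. Then
\[
D\Phi=e^{K_1^2\Phi_0}D\Phi_0,\qquad D^2\Phi(z,z)=e^{K_1^2\Phi_0}\big(D^2\Phi_0(z,z)+K_1^2|D\Phi_0\,z|^2\big).
\]
Since $K_1(1+|z|)|D\Phi_0\,z|\le1+|z|^2+\frac12K_1^2|D\Phi_0\,z|^2$, it follows that
\begin{equation}\label{lyap}
\tfrac12D^2\Phi(u)(z,z)-D\Phi(u)f-K_1(1+|z|)\,|D\Phi(u)z|\ge|z|^2-C .
\end{equation}

By \eqref{Y} and \eqref{lyap}, the bounded process $\Phi(Y)$ has drift at least $|Z|^2-C$. This gives the first bound in \eqref{energy}. By Lemma \ref{lem:avg} and \eqref{lyap}, the bounded process $\int\Phi(u)\gamma_rdx$ has drift at least
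\[
\int\big(|z|^2-C-Cr^{-1}|z|\big)\gamma_r\,dx\ge\frac12\int|z|^2\gamma_r\,dx-Cr^{-2}.
\]
This gives the second bound.

\emph{Step 2.} We bound $R$. By Step 1 the process $\theta$ has finite BMO norm, and $dY=-f\,ds+Z\,d\hW^\theta$ under $\bP^\theta$. In case (a), the drift of $|Y|^2$ under this measure is at least $-C(1+|Y|^2)$. So $|u(t,\xi)|\le C$ for all regular $\xi$, and $R\le C$.

In case (b), fix $\nu\in\mathcal V$. As $\bar Z$ is bounded, there is a bounded process $\vartheta$ with $\nu^*\bar Z\vartheta=K(1+|\bar Z|)|\nu^*\bar Z|$. Under $\bP^{\theta+\vartheta}$ the drift of $\nu\cdot Y$ is at least $-K(1+|Y|)$. Let $R(t)$ be the essential supremum of $|u|$ over times in $[t,T]$. Then
\[
\nu\cdot u(t,\xi)\le C+K\int_t^TR(s)\,ds .
\]
Since $|y|\le C\max_{\nu\in\mathcal V}\nu\cdot y$, Gronwall's inequality gives $R\le C$.
\end{proof}

Let $\pi_M$ be the projection onto the closed ball of radius $M$. Let $b_M$ and $f_M$ be obtained from $b$ and $f$ by replacing the argument $\bar z$ with $\pi_M\bar z$. These coefficients satisfy the hypotheses of Lemma \ref{lem:short}, with a constant $K'$ depending on $K$ and $M$. If $b$ and $f$ are uniformly Lipschitz, we also allow $M=\infty$.

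\begin{prop}\label{prop:dec}
Let $M\ge\operatorname{ess\,sup}|\bar z|$, and let $L$ bound $u$ and its Lipschitz constant. Then $u$ is the decoupling field for $(b_M,\Sigma,f_M)$, all intervals of length at most $\delta(K',L)$ being sufficiently short. The solutions of this FBSDE satisfy $|\bar Z|\le\operatorname{ess\,sup}|\bar z|$. In particular, \eqref{bspde} has at most one solution.
\end{prop}

\begin{proof}
Let $[t,t']$ be such an interval, and let $X$ be the diffusion started from $(t,\xi)$. Under $\bP^\theta$ we have
\[
dX=b_M(s,X,Y,Z)\,ds+\Sigma(s,X,Y)\,d\hW^\theta,\qquad dY=-f_M(s,X,Y,Z)\,ds+Z\,d\hW^\theta,
\]
and $Y_{t'}=u(t',X_{t'})$. This triple is square-integrable by Lemmas \ref{lem:energy} and \ref{lem:bmo}. By Lemma \ref{lem:short}(i), it is the limit of the Picard iterates built from $(\xi,\hW^\theta)$.

The law of $(\xi,\hW^\theta)$ under $\bP^\theta$ is that of $(\xi,\hW)$ under $\bP$. The coefficients and $u$ are functionals of the common component $W$. Hence the solution driven by $(\xi,\hW)$ also satisfies $Y_t=u(t,\xi)$ and $|\bar Z|\le\operatorname{ess\,sup}|\bar z|$.

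These two properties extend from regular to constant $\xi$ by Lemma \ref{lem:short}(iii). They extend to simple $\sG_t$-measurable $\xi$ by restriction to events of $\sG_t$, and then to all $\xi\in L^2(\sG_t)$ by continuity.

For the last assertion, take one $M$ for two given solutions. The decoupling field is unique, and $u$ determines $v$.
\end{proof}

\subsection{The case of a bounded drift}

In this subsection $b$ is bounded, so that $\theta$ is a bounded field. The constants in the next two propositions depend neither on the bound of $b$ nor on $t_0$.

\begin{prop}\label{prop:holder}
There is $\alpha\in(0,1]$, with the same dependence as $C$, such that every solution on $[t_0,T]$ satisfies
\begin{equation}\label{holder}
|u(t,x)-u(t,x')|\le C|x-x'|^\alpha,\qquad\|\bar Z\|^2_{[s,s']}\le C(s'-s)^\alpha .
\end{equation}
The second bound holds along every diffusion started at or before time $s$, for $s'-s\le1$.
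\end{prop}

\begin{proof}
We treat the components one at a time. Suppose that \eqref{holder} holds for $u^l$ and $\bar Z^l$, $l<k$, with an exponent $\alpha'$. For $k=1$ put $\alpha'=1$.

By Assumption \ref{a3} we can write $f^k=\bar z^k\vartheta+f_0$, with fields satisfying
\[
|\vartheta|\le K|\bar z^k|,\qquad|f_0|\le K\Big(1+|u|+|z|+\sum_{l<k}|\bar z^l|^2\Big).
\]
Indeed, let $f_0$ be $f^k$ truncated at the stated level, and take $\vartheta$ parallel to $(\bar z^k)^*$.

The field $\theta_k=\theta+\vartheta$ is bounded, and
\begin{equation}\label{H}
|\theta_k|+|D\Sigma_u|\le C(1+|z|).
\end{equation}
Along any diffusion, \eqref{Y} gives
\begin{equation}\label{Yk}
dY^k=-f_0\,ds+Z^k\,d\hW^{\theta_k},\qquad dX=\bs\theta_k\,ds+\Sigma_u\,d\hW^{\theta_k}.
\end{equation}
By \eqref{energy}, \eqref{H}, Lemma \ref{lem:bmo} and the induction hypothesis, for $0\le s'-s\le1$,
\begin{equation}\label{mom}
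E_s^{\theta_k}\Big(\int_s^{s'}|f_0|\,d\tau\Big)^2\le C(s'-s)^{\alpha'},\qquad
E_s^{\theta_k}|X_{s'}-X_s|^2\le C(s'-s).
\end{equation}

\emph{Step 1. The H\"older bound.} Let $\alpha\in(0,\alpha']$, to be chosen. Let $S$ be the least constant such that, almost surely,
\[
|u^k(t,x)-u^k(t,x')|\le S|x-x'|^\alpha\qquad\text{for all }t\in[t_0,T],\ x,x'\in\bR^d.
\]
It is finite, since $u$ is bounded and Lipschitz. We may assume $S>0$.

Fix $t$ and $x\ne x'$. Put $r=|x-x'|$ and $x_0=(x+x')/2$. If $r\ge1$, the difference of $u^k$ is at most $Cr^\alpha$. So let $r<1$ and $t'=(t+r^2)\wedge T$. For regular $\xi$ with $|\xi-x_0|\le r$, \eqref{Yk} and \eqref{mom} give
\begin{equation}\label{rep}
\big|u^k(t,\xi)-E_t^{\theta_k}u^k(t',X_{t'})\big|\le Cr^\alpha .
\end{equation}
If $t'=T$, then \eqref{rep}, \eqref{mom} and \eqref{env} show that $u^k(t,\xi)$ is within $Cr^\alpha$ of $E[g^k(x_0)|\sF_t]$. So again $|u^k(t,x)-u^k(t,x')|\le Cr^\alpha$.

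Now let $t'=t+r^2$. For $J\ge1$ put
\[
\eta=\min_{|x''-x_0|\le Jr}u^k(t',x''),\qquad\Theta=S(2Jr)^\alpha .
\]
Let $w$ solve \eqref{lin} on $[t,t']$ with
\[
F=\bar z_w\theta_k,\qquad w(t')=\min\Big\{1,\ \frac{(u^k(t')-\eta)^+}\Theta\Big\}.
\]
By Lemma \ref{lem:lin} it exists and $0\le w\le1$. By Lemma \ref{lem:iw}, $w(s,X_s)$ is a $\bP^{\theta_k}$-martingale.

The function $|u^k(t')-\eta-\Theta w(t')|$ is the distance from $u^k(t')$ to the interval $[\eta,\eta+\Theta]$. It vanishes on the ball of radius $Jr$ about $x_0$, and is at most $S|\cdot-x_0|^\alpha$ elsewhere. By \eqref{mom}, its $E_t^{\theta_k}$-expectation at $X_{t'}$ is at most
\[
S(Jr)^{\alpha-2}E_t^{\theta_k}|X_{t'}-x_0|^2\le CJ^{-1}Sr^\alpha .
\]
Together with \eqref{rep} and \eqref{env}, this gives
\[
\big|u^k(t,\xi)-E[\eta|\sF_t]-\Theta\,w(t,\xi)\big|\le C(1+J^{-1}S)\,r^\alpha .
\]
The same holds for a second regular value $\xi'$ with $|\xi'-x_0|\le r$. The term $E[\eta|\sF_t]$ cancels in the difference.

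By \eqref{energy} and \eqref{H}, Proposition \ref{prop:osc} applies with $A=C$. Let $\xi\to x$ and $\xi'\to x'$. We obtain
\[
u^k(t,x)-u^k(t,x')\le\big[(1-c_0)(2J)^\alpha+CJ^{-1}\big]Sr^\alpha+Cr^\alpha ,
\]
where $c_0$ and $C$ do not depend on $J$ or $\alpha$. Choose $J$ with $CJ^{-1}\le c_0/4$. Then choose $\alpha$ with $(1-c_0)(2J)^\alpha\le1-c_0/2$. All cases together give $S\le(1-c_0/4)S+C$. Hence $S\le C$.

\emph{Step 2. Smallness of $\bar Z^k$.} The variable $u^k(s',X_s)$ is measurable with respect to $\sG_s$ and the increments of $W$ on $[s,s']$. Under $\bP^{\theta_k}$ it is therefore the sum of a $\sG_s$-measurable variable and a stochastic integral with respect to $W$ alone. Such an integral is orthogonal to integrals with respect to $B-\int\theta_k\,d\tau$. So \eqref{Yk}, Step 1 and \eqref{mom} give
\[
E_s^{\theta_k}\int_s^{s'}|\bar Z^k|^2d\tau\le E_s^{\theta_k}\Big|u^k(s',X_{s'})-u^k(s',X_s)+\int_s^{s'}f_0\,d\tau\Big|^2\le C(s'-s)^\alpha .
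\]
This holds for all $s\le s'\le s+1$, so it bounds the BMO norm under $\bP^{\theta_k}$. Lemma \ref{lem:bmo} transfers the bound to $\bP$, which completes the induction.
\end{proof}

\begin{prop}\label{prop:grad}
Every solution on $[t_0,T]$ satisfies $|Du|\le C$.
\end{prop}

\begin{proof}
Put $p=Du$ and $\Gamma=(Dv+Dp\,\sigma,\ Dp\,\bs)$. By \eqref{coer}, $|Dp|+|Dv|\le C|\Gamma|$. Also $|D\Sigma_u|\le C(1+|p|)$. Hence
\[
|Dz|\le C|\Gamma|+C(1+|p|)^2 .
\]
Assumption \ref{a2} then gives, for the total derivatives in $x$,
\[
|p|\,\big|D[b(t,x,u,z)]\big|+\big|D[f(t,x,u,z)]\big|\le C(1+|p|)|\Gamma|+C(1+|p|)^3 .
\]
Since $p$ and $b$ are bounded, $F=p\,b+f$ belongs to $\bH^1$. By Lemma \ref{lem:lin}(ii), $(p,Dv)\in\cS([t_0,t'])$ for $t'<T$. Differentiating \eqref{bspde}, we find that this pair solves \eqref{lin} with free term
\[
\bar z_p\theta+F_1,\qquad|F_1|\le C(1+|p|)|\Gamma|+C(1+|p|)^3 .
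\]

Let $X$ be the diffusion started from $(t,\xi)$, and let $P_s=p(s,X_s)$. By Lemma \ref{lem:iw}, $dP=-F_1\,ds+\Gamma\,d\hW^\theta$. Under $\bP^\theta$ the drift of the bounded process $|P|^2$ is at least
\[
|\Gamma|^2-2|P||F_1|\ge-C(1+|P|^2)^2 .
\]
Let
\[
L(t)=1+\sup_{s\in[t,T]}\|p(s)\|^2_{L^\infty(\Omega\times\bR^d)}<\infty .
\]
Since $|P|\le C|\bar Z|$, Proposition \ref{prop:holder} and Lemma \ref{lem:bmo} give, for $t<t'<T$ with $t'-t\le h\le1$,
\[
1+|p(t,\xi)|^2\le E_t^\theta\big(1+|P_{t'}|^2\big)+CL(t)\,E^\theta_t\!\int_t^{t'}\!(1+|P|^2)\,ds
\le E_t^\theta\big(1+|P_{t'}|^2\big)+Ch^\alpha L(t).
\]
As $t'\uparrow T$, the difference $P_{t'}-Dg(X_{t'})$ is bounded and tends to zero in probability, by \eqref{occ} and the continuity of $\varpi u$ in $H^1$. So, for $t'=T$ as well as for $t'<T$,
\[
1+|p(t,\xi)|^2\le L(t')+Ch^\alpha L(t).
\]
This applies to every regular $\xi$ and to every starting time in $[t,t']$. Hence $L(t)\le L(t')+Ch^\alpha L(t)$. Fix $h$ with $Ch^\alpha\le\frac12$. Then $L(t_0)\le2^{1+T/h}L(T)\le C$.
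\end{proof}

\begin{prop}\label{prop:ex}
If $b$ is bounded, then \eqref{bspde} has a solution on $[0,T]$.
\end{prop}

\begin{proof}
Let $L\ge K$ be the a priori bound for $u$ and for its Lipschitz constant given by Lemma \ref{lem:energy} and Proposition \ref{prop:grad}. Put $M=K(L+2)^2$ and
\[
F_M(t,x,y,z)=f_M+(\pi_M\bar z)\,\bs^+b_M .
\]
Since $b$ is bounded, the coefficients $(0,\Sigma,F_M)$ satisfy the hypotheses of Lemma \ref{lem:short}. Let $\delta$ be the corresponding length for this $L$.

Suppose that a solution is known on $[t_1,T]$; initially $t_1=T$. Let $t_0=(t_1-\delta)^+$. Lemma \ref{lem:short}(ii), with terminal function $u(t_1,\cdot)$, extends $u$ to $[t_0,t_1]$, with bound and Lipschitz constant $L+1$.

By Lemma \ref{lem:lin}(i), there is $(U,V)\in\cS([t_0,t_1])$ solving \eqref{lin} for the admissible field $\Sigma_u$, with
\[
F=F_M(t,x,u(t,x),z_U),\qquad U(t_1)=u(t_1).
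\]
Let $(X,Y,Z)$ solve the FBSDE with coefficients $(0,\Sigma,F_M)$ on $[t,t_1]$, from a regular $\xi$. Then $X$ is the diffusion for $\Sigma_u$. By Lemma \ref{lem:iw}, both $U(s,X_s)$ and $Y_s$ solve the BSDE with generator $F_M(s,X_s,u(s,X_s),\cdot)$ and terminal value $u(t_1,X_{t_1})$. Lipschitz BSDEs have at most one solution in $L^{3/2}$ \cite{BDHPS}. So $U(t,\xi)=u(t,\xi)$, that is, $U=u$.

It follows that $|\bar z_U|\le M$ and $F=DU\,b+f$. Thus $(U,V)$ extends the solution to $[t_0,T]$. The a priori estimates restore the bound $L$. After finitely many steps of length $\delta$ we reach $t_0=0$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:pde}]
Uniqueness is contained in Proposition \ref{prop:dec}. The bounded drifts $\pi_nb$ satisfy Assumption \ref{a2} with the same $K$. By the preceding subsection, there are corresponding solutions $(u_n,v_n)$ on $[0,T]$ with $|u_n|+|Du_n|\le C$.

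By Proposition \ref{prop:dec}, $u_n$ is the decoupling field for $(\pi_nb_M,\Sigma,f_M)$, with $M$ and $\delta$ independent of $n$. Lemma \ref{lem:short}(iii) and backward induction over intervals of length $\delta$ show that $u_n(t,x)$ converges in $L^2(\Omega)$ for all $(t,x)$. Hence $u_n$ converges in $\bH^0$ to some $u$.

By \eqref{energy}, $v_n$ is bounded in $\bH^0$. The free terms are at most $C(1+|v_n|)$. So Lemma \ref{lem:lin}(i) shows that $(u_n,v_n)$ is bounded in $\bH^2\times\bH^1$. By interpolation, $Du_n\to Du$ in $\bH^0$. The drifts of $u_n$ are bounded in $\bH^0$, so It\^o's formula for $\|\varpi(u_n-u_{n'})\|_2^2$ gives
\[
\|v_n-v_{n'}\|_{\bH^0}^2\le C\|u_n-u_{n'}\|_{\bH^0}.
\]
Thus $v_n$ converges in $\bH^0$ to some $v$.

The free terms now converge in $\bH^0$. The leading coefficients converge boundedly in measure, and $D^2u_n$ and $Dv_n$ converge weakly. Passing to the limit, we see that $(u,v)$ satisfies \eqref{bspde} and $|u|+|Du|\le C$. As in Lemma \ref{lem:lin}, $\varpi u$ has a version continuous in $H^1$, so $(u,v)\in\cS([0,T])$.
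\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fbsde}]
Let $(u,v)$ be given by Theorem \ref{thm:pde}, and let $M_0=\operatorname{ess\,sup}|\bar z|\le C$. For $M\ge M_0$, Proposition \ref{prop:dec} shows that $u$ is the decoupling field for $(b_M,\Sigma,f_M)$. This FBSDE therefore has a unique solution, with $Y_s=u(s,X_s)$ and $|\bar Z|\le M_0$. The truncation is inactive, so the triple solves \eqref{fbsde}.

Conversely, two solutions of \eqref{fbsde} with bounded $\bar Z$ solve the same truncated system for large $M$, and hence coincide. If $b$ and $f$ are uniformly Lipschitz, take $M=\infty$.
\end{proof}

\section{Two complements}

\subsection{Games in a random environment}

We illustrate the quadratic case by a standard $N$-player game, whose Markovian versions are treated in \cite{BF,XZ}. Let $\Sigma(t,x)$ be admissible, and let $X$ be the diffusion started from $(0,\xi)$. Let the fields $h^k(t,x)$ and the $\sF_T$-measurable functions $g^k(x)$ be bounded and uniformly Lipschitz in $x$.

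Player $k$ chooses a bounded $(\sG_t)$-predictable process $\beta^k$ in $\bR^d$. Under $\bP^\theta$ with $\theta=\bs^+\sum_l\beta^l$, the state has drift $\sum_l\beta^l$. The cost of player $k$ is
\[
J^k(\beta)=E^\theta\Big[g^k(X_T)+\int_0^T\Big(\tfrac12|\beta^k_s|^2+h^k(s,X_s)\Big)ds\Big].
\]

\begin{cor}
For every $T$, the game has a Nash equilibrium in bounded feedback form, $\hat\beta^k_s=-Du^k(s,X_s)^*$.
\end{cor}

\begin{proof}
The coefficients $b=-\sum_l(\bar z^l\bs^+)^*$ and $f^k=\frac12|\bar z^k\bs^+|^2+h^k$ satisfy Assumptions \ref{a2}, \ref{a3} and \ref{a4}(b). Here $\mathcal V$ consists of the coordinate vectors and their opposites. Let $u$ be given by Theorem \ref{thm:pde}. Suppose that $\beta^l=\hat\beta^l$ for $l\ne k$. By Lemma \ref{lem:iw}, the drift of $u^k(s,X_s)$ under $\bP^\theta$ is $\frac12|\beta^k-\hat\beta^k|^2-\frac12|\beta^k|^2-h^k$. Hence
\[
J^k(\beta)=Eu^k(0,\xi)+\frac12E^\theta\int_0^T|\beta_s^k-\hat\beta_s^k|^2ds,
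\]
which is least for $\beta^k=\hat\beta^k$.
\end{proof}

\subsection{Super-parabolicity is needed}

For deterministic data, the condition $\Sigma\Sigma^*\ge\lambda\mathrm{Id}$ suffices for well-posedness. The following elementary example shows that it does not suffice for random data.

\begin{prop}
Let $\Sigma=(\sigma,\bs)$ be a constant matrix. The following are equivalent.

(i) The FBSDE \eqref{fbsde} is uniquely solvable for all $T$ and $\xi$, and all data $b,f,g$ which are uniformly Lipschitz in $(x,y,z)$ and bounded at $(y,z)=0$.

(ii) The matrix $\bs\bs^*$ is positive definite.
\end{prop}

\begin{proof}
Theorem \ref{thm:fbsde} shows that (ii) implies (i). If (ii) fails, there is a unit vector $e$ with $e^*\bs=0$. Take $N=1$ and
\[
b=ye,\qquad f=0,\qquad g(x)=\sin\big(e\cdot(x-\sigma W_T)\big),\qquad t=0,\quad\xi=0 .
\]
The triple $X_s=cse+\Sigma\hW_s$, $Y_s=c$, $Z_s=0$ is a solution whenever $c=\sin(cT)$. For $T>1$ there are at least three such numbers $c$. For $N>1$, add zero components.
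\end{proof}

\end{document}
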